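\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{Monodromy-free operators and tuples of Maya diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Rational Schr\"odinger potentials with trivial monodromy have been
  classified when they decay at infinity and when they grow
  quadratically. In the second case they come from Hermite Wronskians
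  and are labelled by one Maya diagram. We treat arbitrary polynomial
  growth. For every polynomial $V$ of degree $d\geq2$ there are
  finitely many monodromy-free potentials $V-2(\log\tau)''$ with
  $\deg\tau=N$. They form a branched covering of the space of
  polynomials $V$, whose sheets are labelled by the $(d-1)$-tuples of
  Maya diagrams of total size $N$.

  The method applies to operators of any order. We use it to prove,
  for $\mathfrak{sl}_n$, the conjecture of Masoero and Raimondo on the
  number of quantum KdV opers: for generic parameters, the opers with
  $N$ additional singularities are as many as the $(n-1)$-coloured
  partitions of $N$.
\end{abstract}

\maketitle

\section{Introduction}

A Schr\"odinger operator with a rational potential is monodromy-free
if its eigenfunctions are meromorphic for every eigenvalue. The
potential then has the form
\begin{equation}\label{eq:U}
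  U=V-2(\log\tau)'',
\end{equation}
where $V$ and $\tau$ are polynomials. If the roots $z_1,\dots,z_N$ of
$\tau$ are simple, the property amounts to the Calogero--Moser
equilibrium equations
\begin{equation}\label{eq:locus}
  V'(z_i)=\sum_{j\neq i}\frac{4}{(z_i-z_j)^3},\qquad i=1,\dots,N.
\end{equation}
Duistermaat and Gr\"unbaum \cite{DG} showed that for $V=0$ these
potentials are the rational solutions of the KdV hierarchy. Oblomkov
\cite{Ob} showed that for $V=z^2$ the polynomial $\tau$ is a Wronskian
of Hermite polynomials. G\'omez-Ullate, Grandati and Milson
\cite{GGM,GGM2} index such Wronskians by Maya diagrams. They obtain
rational solutions of Painlev\'e systems from \emph{cyclic} Maya
diagrams, which they classify by decomposing one diagram into a tuple
of diagrams.

For $V=0$ and $V=z^2$ all the potentials are produced by Darboux
transformations. Gibbons and Veselov \cite{GV} took up the case of
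sextic growth, and found monodromy-free potentials that are not
Darboux transforms of the quasi-exactly solvable ones. More recently,
Masoero and Ruzza \cite{MRu} have dealt with the radial harmonic
oscillator, and Grigorev and Mukhin \cite{GM} have related
monodromy-free operators to affine master functions. We know of no
description of all the potentials \eqref{eq:U} for any $V$ of degree
greater than two.

A problem of the same kind, for operators of higher order, arises in
conformal field theory. Extending the second order construction of
\cite{BLZ}, Feigin and Frenkel \cite{FF} proposed that the states of
the quantum $\mathfrak{sl}_n$-KdV model correspond to the equations
\begin{equation}\label{eq:oper}
  \psi^{(n)}+\sum_{i=2}^n\frac{r_i+zh_i(z)}{z^i}\,\psi^{(n-i)}
  =\bigl(z^{1-n}+Ez^{\kappa-n}\bigr)\psi .
\end{equation}
Here $\kappa$ and the $r_i$ are constants, and the $h_i$ are rational
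functions that are regular at $0$ and vanish at infinity. At each of
their $N$ poles the exponents must be $-1,1,\dots,n-2,n$ and the
monodromy must be trivial for all $E$. Masoero and Raimondo \cite{MR}
wrote these conditions as an algebraic system, for every simply laced
Lie algebra. Define $p_\mu(N)$ by
\[
  \sum_{N\geq0}p_\mu(N)q^N=\prod_{j\geq1}(1-q^j)^{-\mu}.
\]
Their conjecture, in type $A$, is that for generic parameters there
are exactly $p_{n-1}(N)$ equations \eqref{eq:oper}. This number is the
dimension of level $N$ in a generic highest weight module of the
$W_n$-algebra. Our concern is the case $n\geq3$, where to our
knowledge the count has been checked only at low levels.

In this paper we solve both problems. Theorem~\ref{thm:A} shows that
for \emph{every} $V$ of degree $d\geq2$ there are exactly $p_{d-1}(N)$
monodromy-free potentials \eqref{eq:U} with $\deg\tau=N$, counted with
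multiplicity. They are all obtained by placing a Maya diagram at each
critical point of a polynomial whose critical points are far apart,
and then continuing analytically in the coefficients of that
polynomial. Theorem~\ref{thm:B} proves the Masoero--Raimondo
conjecture for $\mathfrak{sl}_n$. We do not obtain closed formulas for
the potentials. Nor do we treat the types $D$ and $E$, or identify the
spectral determinants of \eqref{eq:oper} with eigenvalues of quantum
operators.

Our approach takes from \cite{GGM} the use of Maya diagrams, which
enter in two ways. The exponents at a pole form a cyclic Maya diagram,
and a cluster of poles is modelled on a Hermite $\tau$-function. The
picture of poles that condense at critical points, along the roots of
Hermite Wronskians, is due to Conti and Masoero \cite{CM}. They
developed it for second order operators at large angular momentum, and
theirs is the closest earlier work. Their perturbative analysis was
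limited by the multiple roots of the Wronskians. We avoid this
difficulty by working on Wilson's completed Calogero--Moser space
\cite{W}, which is smooth at collisions. In particular, we do not need
the conjecture, recorded in \cite{FHV}, that the non-zero roots of a
Hermite Wronskian are simple.

Section~\ref{sec:maya} attaches cyclic Maya diagrams to the poles of a
monodromy-free operator and defines the two families to be studied. In
Section~\ref{sec:CM} we identify the monodromy-free members of each
family with the zeros of a vector field. Section~\ref{sec:hermite}
describes these zeros in the semiclassical limit by tuples of Maya
diagrams. Section~\ref{sec:class} shows that there are no other zeros,
deduces the two main theorems, and gives examples.

\section{Monodromy-free operators and cyclic Maya diagrams}
\label{sec:maya}

This section translates trivial monodromy at a point into the
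existence of an invariant space of Laurent series. The terminology for
Maya diagrams is that of \cite{GGM}.

\begin{definition}
  A \emph{Maya diagram} is a set $M\subset\Z$ that is bounded above
  and whose complement is bounded below. Its \emph{index} is
  $\#(M\cap\Z_{\geq0})-\#(\Z_{<0}\setminus M)$. Its \emph{size} $|M|$
  is the number of pairs $s<m$ with $s\notin M$ and $m\in M$.
\end{definition}

The diagrams of index zero are the sets $\{\lambda_i-i:i\geq1\}$,
where $\lambda$ is a partition, and $|M|=|\lambda|$. Hence $p_\mu(N)$
counts the $\mu$-tuples of such diagrams of total size $N$. If
$\lambda$ has $q$ parts, the \emph{Hermite $\tau$-function} of $M$ is
\[
  \tau_M=\Wr[H_{\lambda_q},H_{\lambda_{q-1}+1},\dots,
  H_{\lambda_1+q-1}],\qquad \deg\tau_M=|M|.
\]
Oblomkov's theorem (\cite{Ob}, see also \cite[Section 3]{CM}) states
that $M\mapsto z^2-2(\log\tau_M)''$ is a bijection from the diagrams
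of index zero to the monodromy-free potentials \eqref{eq:U} with
$V=z^2$.

A diagram is \emph{$(n,n)$-cyclic} if $M$ and $M+n$ differ at exactly
$n$ sites. These are the interlacings of $n$ diagrams of genus zero,
\begin{equation}\label{eq:cyclic}
  M=\bigcup_{i=0}^{n-1}\{nq+i:q<q_i\},\qquad q_i\in\Z.
\end{equation}
The \emph{flip sites}, where $M$ and $M+n$ differ, are $e_i=nq_i+i$,
and the index is $\sum q_i$. For $n=2$ and index zero, the
corresponding partitions are the staircases $(l,l-1,\dots,1)$.

\begin{definition}
  Let $x\in\C$ and $t=z-x$. A \emph{lattice} at $x$ is a vector space
  $\cV_x$ with $t^m\C[[t]]\subset\cV_x\subset t^{-m}\C[[t]]$ for some
  $m$. Its Maya diagram $M_x$ is the set of integers that are not the
  order of any element of $\cV_x$.
\end{definition}

Throughout, $D=\hbar\,d/dz$. An operator $L$ has \emph{trivial
monodromy} at $x$ if, for every $E$, all solutions of $L\psi=E\psi$
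are meromorphic at $x$. For $n=2$ the following is in essence the
criterion of \cite{DG}.

\begin{proposition}\label{prop:local}
  Let $\hbar\neq0$ and $L=\rho\,(D^n+u_1D^{n-1}+\dots+u_n)$, where the
  $u_i$ are meromorphic at $x$ and $\rho$ is holomorphic and non-zero
  there. Then $L$ has trivial monodromy at $x$ if and only if it
  preserves a lattice at $x$. This lattice is unique. Its diagram is
  $(n,n)$-cyclic, with the exponents of $L$ as flip sites, and it has
  index zero if and only if $u_1$ is regular at $x$.
\end{proposition}

\begin{proof}
  We have $Lt^s=I(s)t^{s-n'}+\cdots$ for some $n'\geq n$ and some
  non-zero polynomial $I$ of degree at most $n$. Equality $n'=n$ means
  that $x$ is a Fuchsian point.

  Suppose that $L$ preserves $\cV_x$, and let $\Sigma=\Z\setminus M_x$.
  The least element of $\Sigma$ in each residue class modulo $n'$ is a
  root of $I$. Hence $n'=n$, and these least elements $e_i$ are all
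  the roots. Every other $s\in\Sigma$ has $s-n\in\Sigma$, so $M_x$ has
  the form \eqref{eq:cyclic}. Take $f\in\cV_x$ of order $e_i$. If
  $(L-E)f$ has order $s$, then $s+n>e_i$, and its leading term can be
  removed by adding to $f$ an element of $\cV_x$ of order $s+n$.
  Iteration gives $n$ independent Laurent series solutions, which
  converge because the point is Fuchsian.

  The sum of two invariant lattices is an invariant lattice with the
  same diagram, so the two coincide. The last claim follows from
  $\sum e_i=\binom n2-\hbar^{-1}\Res_xu_1$.

  Conversely, let the monodromy be trivial, so that $x$ is Fuchsian.
  The solutions with fixed Cauchy data at a nearby point are entire in
  $E$ and have order at least $\min e_i$. Their Taylor coefficients in
  $E$ span $\bigcup_j\ker L^j$, which therefore obeys the same bound.
  The space $\ker L^j$ has $nj$ distinct orders, all of them roots of
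  $I(s)I(s-n)\cdots I(s-nj+n)$. So the $e_i$ are distinct modulo $n$,
  every large integer is an order, and the $t$-adic closure of
  $\bigcup_j\ker L^j$ is an invariant lattice.
\end{proof}

Let the index be zero. Then $|M_x|=0$ means that $\cV_x=\C[[t]]$, that
is, that $L$ is regular at $x$. Likewise $|M_x|=1$ means that the
exponents are $-1,1,\dots,n-2,n$.

We shall study operators of the form
\begin{equation}\label{eq:L}
  L=\rho\Bigl(D^n+\sum_{i=1}^n(a_i+\nu^{1-i}h_i)D^{n-i}\Bigr),
  \qquad n\geq2,\quad a_1=0,
\end{equation}
where the fixed data $\rho,\nu,a_i$ belong to one of two families.
\begin{itemize}
\item[(A)] $\rho=\nu=1$. The $a_i$ are polynomials, $-a_n$ is monic of
  degree $d\geq2$, and $\deg a_i<id/n$ for $i<n$.
\item[(B)] $\rho=z^{n-\kappa}$ with $\kappa\neq0,1$, and $\nu=z$.
  Moreover $a_i=r_iz^{-i}$ for $1<i<n$, and $a_n=r_nz^{-n}-z^{1-n}$.
\end{itemize}
The data are recorded by the \emph{symbol}
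$W(z,y)=\rho\,(y^n+\sum a_iy^{n-i})$.

\begin{definition}
  The operator \eqref{eq:L} is \emph{admissible} if the $h_i$ are
  rational, vanish at infinity, and in case (B) are regular at $0$. It
  is a \emph{monodromy-free extension} of $W$ if, in addition, $h_1=0$
  and the monodromy is trivial at every pole of the $h_i$. Its
  \emph{level} is $N=\sum_x|M_x|$. It is \emph{simple} if $|M_x|=1$ at
  each of these poles.
\end{definition}

For $\hbar=1$ and $n=2$, case (A) gives the potentials \eqref{eq:U}
with $V$ monic, which can always be arranged by rescaling $z$. For
$\hbar=1$ the simple extensions in case (B) are the opers
\eqref{eq:oper}. Both families have the scaling symmetry
\begin{equation}\label{eq:scaling}
  (z,y,\hbar)\mapsto(t^nz,t^\ell y,t^{n+\ell}\hbar),\qquad
  a_i(z)\mapsto t^{i\ell}a_i(t^{-n}z),
\end{equation}
where $\ell=d$ in case (A) and $\ell=1-n$ in case (B). It multiplies
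$\hbar$ and each free parameter by a positive power of $t$. Small
$\hbar$ is therefore equivalent to $\hbar=1$ and large parameters.

\section{Calogero--Moser $\tau$-functions}\label{sec:CM}

We now recall how families of lattices are parametrized by matrices,
and then express the existence of an operator that preserves them as
the vanishing of a vector field.

Let $X,Y$ be $N\times N$ matrices, $v$ a column and $w$ a row. Let
$\cA_N$ be the ring of $\mathrm{GL}_N$-invariant functions on the
scheme
\begin{equation}\label{eq:CM}
  [Y,X]+\hbar=vw,
\end{equation}
where $\hbar$ is also a variable. Write $\fC_N$ for the spectrum of
$\cA_N$, and $\fC_N^\hbar$ for its fibres. For $\hbar\neq0$ the fibre
is a smooth variety of dimension $2N$, whose points are the orbits
\cite{W}. By \cite{GG}, the ring $\cA_N$ is flat over $\C[\hbar]$, and
restriction to diagonal $X,Y$ and $v=w=0$ gives
\begin{equation}\label{eq:sym}
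  \cA_N/\hbar\cA_N\cong\C[(\C^2)^N]^{S_N}.
\end{equation}
We call a point of $\fC_N^0$ a \emph{configuration}. It consists of
$N$ points of the $(z,y)$-plane, with repetitions allowed.

Set $\tau(z)=\det(z-X)$ and
\begin{equation}\label{eq:k}
  k(z,y)=1-w(z-X)^{-1}(y-Y)^{-1}v
  =\det\bigl(1-\hbar(z-X)^{-1}(y-Y)^{-1}\bigr).
\end{equation}
The second equality follows from $vw=[y-Y,z-X]+\hbar$. It shows that
$\hbar^{-1}wX^iY^jv$ lies in $\cA_N$ and is congruent to $\tr X^iY^j$
modulo $\hbar$. Power sums generate \eqref{eq:sym}, so each of these
two sets of functions generates the graded ring $\cA_N$ over
$\C[\hbar]$.

Fix a simply connected domain $\Omega$, namely $\C$ in case (A), and
the plane slit along a ray from $0$ in case (B). Let $\cO$ be the ring
of holomorphic functions on $\Omega$, and let $\fC_N(\Omega)$ be the
open set where $\spec X\subset\Omega$. For $P\in\fC_N(\Omega)$ with
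$\hbar\neq0$ define
\begin{equation}\label{eq:V}
  \cV_P=\bigl\{g-w(z-X)^{-1}u:\ g\in\cO,\ u\in\cO^N,\
  (D-Y)u-gv\in(z-X)\cO^N\bigr\}.
\end{equation}
This is a form of the monad description of Wilson's spaces; compare
\cite{BGK}. Clearly $\tau\cO\subset\cV_P\subset\tau^{-1}\cO$. The same
formula with power series defines lattices $\cV_{P,x}$. By
interpolation of $u$, the space $\cV_P$ consists of the meromorphic
functions whose expansions lie in these lattices.

Multiplication of $g$ and $u$ by $e^{F/\hbar}$, with $F\in\cO$, gives
\begin{equation}\label{eq:gauge}
  e^{F/\hbar}\,\cV_{(X,Y)}=\cV_{(X,Y+F'(X))}.
\end{equation}
By \eqref{eq:CM}, the substitution $(g,u)\mapsto(g+wh,u+(z-X)h)$
affects neither the function nor the condition in \eqref{eq:V}. So $u$
may be taken constant, and the condition becomes $Yu+g(X)v=0$.
Together with \eqref{eq:gauge} this yields, for any $y\notin\spec Y$,
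\begin{equation}\label{eq:param}
  \cV_P=\bigl\{e^{zy/\hbar}\bigl(g-w(z-X)^{-1}(y-Y)^{-1}g(X)v\bigr):
  g\in\cO\bigr\}.
\end{equation}
The term added to $g$ is the sum of the principal parts of the
bracket, and we call $g$ its regular part. The choice $g=1$ gives the
Baker function $\psi=e^{zy/\hbar}k$. The derivative
$(\hbar\partial_y)^i\psi$ corresponds to a monic polynomial $g$ of
degree $i$, so these derivatives span a dense subspace.

We need the following results, in which Wilson's spectral variable is
our $z$. The two variables enter \eqref{eq:k} symmetrically.

\begin{theorem}[Wilson \cite{W}]\label{thm:W}
  Fix $\hbar\neq0$.
  \begin{enumerate}
  \item The map $P\mapsto(\cV_{P,x})_{x\in\C}$ is a bijection from
    $\fC_N^\hbar$ to the families of lattices whose diagrams have index
    zero and total size $N$. Moreover $\tau=\prod_x(z-x)^{|M_x|}$.
  \item Let $K$ be the pseudo-differential operator with
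    $Ke^{zy/\hbar}=\psi$, and let $A_j$ be the differential part of
    $KD^jK^{-1}$. Let $\alpha_j$ be the vector field
    $\dot X=-jY^{j-1}$, $\dot Y=0$. Then
    $(A_j-\hbar\alpha_j)\psi=y^j\psi$.
  \item Let $\hbar=1$. If the only non-trivial lattice is at $0$ and
    is spanned by monomials, then $\det(\sum_j jt_jY^{j-1}-X)$ is a
    non-zero multiple of the Schur function of the corresponding
    partition, in the KP times $t_j$.
  \end{enumerate}
\end{theorem}

A \emph{vertical field} is a holomorphic derivation, on an open subset
of $\fC_N$, that annihilates $\hbar$. Its \emph{reduction} is its
restriction to $\hbar=0$. We say that the reduction is \emph{induced
by} a function $G(z,y)$ if it moves every point of a configuration
along
\[
  \mathsf H_G=G_z\partial_y-G_y\partial_z .
\]
Such a reduction vanishes at a configuration only if all its points
are critical for $G$. To see this, apply it to $\sum_if(z_i,y_i)$,
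where the differential of the polynomial $f$ is prescribed at each of
the distinct points.

\begin{theorem}\label{thm:field}
  For each symbol $W$ there is a vertical field $\xi$ on
  $\fC_N(\Omega)$, holomorphic in the parameters of $W$, whose
  reduction is induced by $W$ and which has the following property.
  For $\hbar\neq0$, passing to invariant lattices is a bijection from
  the monodromy-free extensions of level $N$ with poles in $\Omega$ to
  the zeros of $\xi$ in $\fC_N^\hbar$.
\end{theorem}

We prepare the proof with two lemmas. A \emph{section} is a function
$f(z;P')$, defined for $P'$ in an open subset of a fibre
$\hbar\neq0$, such that $\tau f$ is holomorphic and
$f(\,\cdot\,;P')\in\cV_{P'}$. Let $R$ be a differential operator with
coefficients in $\cO[\tau^{-1}]$, and let $\eta$ be a tangent vector
to the fibre at $P$. We call the pair $(R,\eta)$ \emph{compatible} at
$P$ if
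\[
  Rf-\hbar\,\eta(f)\in\cV_P\quad\text{for every section $f$ near $P$.}
\]
Compatible pairs form a vector space. By \eqref{eq:param} each element
of $\cV_P$ extends to a section, so $(R,0)$ is compatible exactly when
$R$ preserves $\cV_P$.

\begin{lemma}\label{lem:rigid}
  Let $(R,\eta)$ be compatible. If $R\neq0$, its leading coefficient
  has no poles in $\Omega$. If $R=0$, then $\eta=0$.
\end{lemma}

\begin{proof}
  Let $R=r(z)D^j+\cdots$. As $y\to\infty$,
  \[
    e^{-zy/\hbar}(R\psi-\hbar\,\eta(\psi))=r(z)y^j+O(y^{j-1}).
  \]
  The regular part is $O(y^j)$, so by \eqref{eq:param} the principal
  parts are $O(y^{j-1})$. Thus $r$ has no poles. If $R=0$, the left
  side is $-\hbar\,\eta(k)$. This is rational in $z$ and vanishes at
  infinity, so its regular part is zero. By \eqref{eq:param},
  $\eta(k)=0$. The coefficients of $k$ generate the functions on the
  fibre, so $\eta=0$.
\end{proof}

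The next construction is a version of the additional symmetries of the
KP hierarchy \cite{OS}. Call a function of $(z,P)$ \emph{tame} if its
product with some power of $\tau$ is holomorphic on
$\Omega\times\fC_N(\Omega)$, the fibre $\hbar=0$ included.

\begin{lemma}\label{lem:pairs}
  For $g\in\cO$ and $j\geq0$ there are an operator
  $A_{g,j}=gD^j+\hbar R_{g,j}$ and a vertical field $\alpha_{g,j}$ that
  are compatible wherever $\hbar\neq0$. The operator $R_{g,j}$ has
  order less than $j$ and tame coefficients, and the reduction of
  $\alpha_{g,j}$ is induced by $gy^j$. Both are linear in $g$ and
  holomorphic in any parameters on which $g$ depends holomorphically.
\end{lemma}

\begin{proof}
  For $F\in\cO$ let $\beta_F$ be the field $\dot X=0$,
  $\dot Y=F'(X)$. Differentiation of \eqref{eq:gauge} shows that
  $F-\hbar\beta_F$ takes sections to sections.

  The same holds for $A_j-\hbar\alpha_j$. Indeed, divide $g$ in
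  \eqref{eq:param} by $\tau^m$. This writes any section as $\tau^m$
  times a holomorphic function, plus a combination of the
  $\partial_y^i\psi$ with coefficients holomorphic in $P$. For large
  $m$ the first term is sent into $\tau\cO$, and the second is covered
  by Theorem~\ref{thm:W}(2).

  Now choose $F$ with $(j+1)F'=g$. The commutator
  \[
    \hbar^{-1}[A_{j+1}-\hbar\alpha_{j+1},F-\hbar\beta_F]
    =A_{g,j}-\hbar\alpha_{g,j}
  \]
  also preserves sections, where
  \[
    A_{g,j}=\hbar^{-1}[A_{j+1},F]+\beta_F(A_{j+1}),\qquad
    \alpha_{g,j}=[\beta_F,\alpha_{j+1}].
  \]
  By \eqref{eq:k}, the operator $\hbar^{-1}(K-1)$ has negative order
  and tame coefficients. Hence $\hbar^{-1}(A_{j+1}-D^{j+1})$ has order
  at most $j-1$ and tame coefficients, which gives the form of
  $A_{g,j}$. The reduction is as stated because
  $[\mathsf H_F,\mathsf H_{y^{j+1}}]=\mathsf H_{gy^j}$. Finally, $g$
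  enters only through derivatives and Cauchy integrals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
  At each point $P$ we put
  \[
    L_P=\sum_{j=0}^nA_{g_j,j},\qquad
    \xi(P)=\sum_{j=0}^n\alpha_{g_j,j},
  \]
  where the functions $g_j=g_j(\,\cdot\,;P)$ are chosen in decreasing
  order of $j$, starting from $g_n=\rho$. The coefficient of $D^{n-i}$
  in $L_P$ is $g_{n-i}+\hbar f_i$, where $f_i$ is tame and depends only
  on the earlier choices. Let $h_i$ be the sum of the principal parts
  of $\hbar f_i\nu^{i-1}/\rho$ in $\Omega$, and set
  \[
    g_{n-i}=\rho\,(a_i+\nu^{1-i}h_i)-\hbar f_i .
  \]
  This function has no poles, is holomorphic in $(z,P)$ by Cauchy's
  formula, and equals $\rho a_i$ when $\hbar=0$. Thus $L_P$ is
  admissible, $\xi$ is a vertical field with the required reduction,
  and $(L_P,\xi(P))$ is compatible.

  If $\xi(P)=0$ and $\hbar\neq0$, then $L_P$ preserves the lattices
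  $\cV_{P,x}$, whose diagrams have index zero. By
  Proposition~\ref{prop:local} the monodromy is trivial and $h_1$ has
  no poles, so $h_1=0$.

  Conversely, let $L$ be a monodromy-free extension of level $N$. By
  Proposition~\ref{prop:local} and Theorem~\ref{thm:W}, its invariant
  lattices come from a unique point $P$. The pair $(L_P-L,\xi(P))$ is
  compatible. If $L_P\neq L$, the leading coefficient of the difference
  is $\rho\nu^{1-i}h$, where $h\neq0$ is rational, vanishes at infinity
  and has all its poles in $\Omega$. This contradicts
  Lemma~\ref{lem:rigid}. Hence $L=L_P$, and the same lemma gives
  $\xi(P)=0$.
\end{proof}

\begin{remark}\label{rem:schr}
  The last argument shows that there is only one compatible pair whose
  operator is admissible. For $W=y^2-V(z)$ it must therefore be
  \[
    L_P=A_2-V=D^2+2\hbar^2(\log\tau)''-V,\qquad \xi=\alpha_2-\beta_V .
  \]
  In this case the zeros of $\xi$ are the critical points of the
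  Calogero--Moser Hamiltonian $\tr(Y^2-V(X))$.
\end{remark}

\section{Hermite-type equilibria}\label{sec:hermite}

In this section we find the zeros of $\xi$ that lie near a
configuration of critical points of $W$.

\begin{definition}
  A critical point $(z_a,y_a)$ of $W$ is of \emph{Hermite type} if it
  is non-degenerate and $W_{yy}\neq0$ there. Near such a point the
  curve $W_y=0$ is a graph over the $z$-axis. Let $\phi(z)$ and $b(z)$
  be the restrictions of $W$ and $W_{yy}$ to this curve, and fix a
  square root $\omega_a$ of $-\phi''(z_a)/b(z_a)$. The point is
  \emph{anharmonic} if
  \begin{equation}\label{eq:anh}
    3b'\phi''+2b\phi'''\neq0\quad\text{at } z_a .
  \end{equation}
  The symbol $W$ is \emph{good} if all its critical points are of
  Hermite type and the $z_a$ are distinct.
\end{definition}

\begin{theorem}\label{thm:hermite}
  Let $W$ be good, with all $z_a$ in $\Omega$, and let $N=\sum N_a$.
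  The configuration in which $(z_a,y_a)$ occurs $N_a$ times has a
  neighbourhood in $\fC_N$ with the following properties, for all small
  $\hbar\neq0$.
  \begin{enumerate}
  \item The zeros of $\xi$ in the intersection of this neighbourhood
    with $\fC_N^\hbar$ are non-degenerate. They correspond bijectively
    to the tuples $(M_a)$ of Maya diagrams of index zero with
    $|M_a|=N_a$.
  \item For the zero labelled by $(M_a)$, the roots of $\tau$ are
    \begin{equation}\label{eq:poles}
      z_a+(\hbar/\omega_a)^{1/2}\bigl(\zeta+o(1)\bigr),\qquad
      \tau_{M_a}(\zeta)=0 .
    \end{equation}
  \item If the critical points are anharmonic, these roots are simple.
  \end{enumerate}
\end{theorem}

Two lemmas reduce the proof to the harmonic oscillator. Let $\fP$ be
the fibre product of the spaces $\fC_{N_a}$ over the $\hbar$-line. Its
coordinate ring is flat over $\C[\hbar]$ and is bigraded, with
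$X_a,Y_a,\hbar$ of bidegrees $(1,0),(0,1),(1,1)$. By \emph{degree} we
mean total degree. For $\hbar\neq0$ the first lemma is Wilson's
factorization \cite{W}.

\begin{lemma}\label{lem:factor}
  Let $\Omega_a$ be disjoint discs. The open subset of $\fC_N$ where
  $X$ has $N_a$ eigenvalues in $\Omega_a$ is biholomorphic to the open
  subset of $\fP$ where $\spec X_a\subset\Omega_a$. The isomorphism
  preserves $\hbar$ and the lattices, and commutes with the scaling of
  $(Y,\hbar)$.
\end{lemma}

\begin{proof}
  Put $X$ in block diagonal form. The diagonal blocks of
  \eqref{eq:CM} define a point of $\fP$. The other blocks read
  $Y_{ac}X_c-X_aY_{ac}=v_aw_c$ and determine $Y_{ac}$. The spectral
  projectors of $X$, and the solutions of these equations, are Cauchy
  integrals of resolvents. Hence the traces on either side are
  holomorphic functions on the other. Near a point of $\Omega_a$ the
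  matrices $z-X_c$ with $c\neq a$ are invertible. In \eqref{eq:V} we
  may then take $u_c=0$, and only the $a$-th block of the condition
  remains.
\end{proof}

\begin{lemma}\label{lem:degree}
  A non-zero polynomial vertical field on $\fP$ of bidegree $(i,l)$ has
  $i\geq-1$ and $i+l\geq-1$. If $i=-1$ or $i+l\leq0$, a field of this
  bidegree is determined by its reduction.
\end{lemma}

\begin{proof}
  By flatness we may divide the field by a power of $\hbar$ and obtain
  one with non-zero reduction. The reduction is a vector field on
  $\C^{2N}/\prod S_{N_a}$. The group acts freely outside a set of
  codimension two, so the reduction lifts to a polynomial vector field
  on $\C^{2N}$, for which the inequalities are clear. A field with zero
  reduction is $\hbar$ times a field of bidegree $(i-1,l-1)$, and this
  gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hermite}, parts (1) and (2)]
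  Apply Lemma~\ref{lem:factor} with discs centred at the $z_a$. In each
  factor, translate the critical point to the origin, and add a
  multiple of $X_a$ to $Y_a$ so as to remove the mixed quadratic term
  of $W$. In the new coordinates, with $a$ suppressed,
  \[
    W=\mathrm{const}+c_{20}z^2+c_{02}y^2
    +\sum_{i+l\geq3}c_{il}z^iy^l,\qquad \omega_a^2=-c_{20}/c_{02}.
  \]
  Expand $\xi=\sum\xi^{(j)}$ by degree at the vertex of the cone $\fP$.
  By Lemma~\ref{lem:degree} there are no terms with $j<0$, and
  $\xi^{(0)}$ acts on the $a$-th factor as
  $c_{02}(\alpha_2-\beta_{\omega_a^2z^2})$.

  On the fibre $\hbar=0$ the only zero of $\xi^{(0)}$ is the vertex. On
  the fibre $\hbar=1$ its zeros are given by Theorem~\ref{thm:field},
  Remark~\ref{rem:schr} and Oblomkov's theorem. They are labelled by
  the tuples $(M_a)$, and $\det(z-X_a)$ is proportional to
  $\tau_{M_a}(\omega_a^{1/2}z)$. On each factor, $\xi^{(0)}$ is a
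  multiple of the generator of the $\C^*$-action that multiplies
  $Y_a\pm\omega_aX_a$ by $t^{\pm1}$. Such an action can be linearized
  at a fixed point, so these isolated zeros are non-degenerate.

  Let $\epsilon^2=\hbar$. Dilation by $\epsilon$ pulls $\xi$ back to
  the field
  \[
    \xi_\epsilon=\sum_{j\geq0}\epsilon^j\xi^{(j)}
  \]
  on the fibre $\hbar=1$. By the implicit function theorem, each zero
  $P_0$ of $\xi^{(0)}$ continues to a locally unique, non-degenerate
  zero $P_\epsilon$ of $\xi_\epsilon$. These zeros satisfy
  \eqref{eq:poles}.

  To see that there are no others, take any sequence of zeros of $\xi$
  with $\hbar\neq0$ that tends to the vertex. Dilate each term to have
  norm one, for a fixed homogeneous norm on $\fP$. A subsequence
  converges to a zero of $\xi^{(0)}$ other than the vertex, so the
  limit has $\hbar\neq0$. If instead we dilate to $\hbar=1$, a
  subsequence therefore converges to some $P_0$. By local uniqueness
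  its terms are eventually of the form $P_\epsilon$.
\end{proof}

The polynomials $\tau_{M_a}$ may have multiple roots. We show that the
cubic terms of $W$ split each of them along the KdV flow.

\begin{proof}[Proof of Theorem~\ref{thm:hermite}, part (3)]
  We first put $\xi_\epsilon$ in Poincar\'e--Dulac normal form. The
  vertical fields of degree $j$ form a finite-dimensional space, on
  which $\operatorname{ad}\xi^{(0)}$ is semisimple because it comes
  from a torus action. We may thus choose successively fields $\eta_j$
  of degree $j$, in the image of $\operatorname{ad}\xi^{(0)}$, such
  that the composition of flows
  \[
    \Phi=\exp(\epsilon\eta_1)\circ\dots\circ\exp(\epsilon^N\eta_N)
  \]
  makes $\Phi^*\xi_\epsilon$ commute with $\xi^{(0)}$ modulo
  $\epsilon^{N+1}$. A field that commutes with $\xi^{(0)}$ vanishes at
  the non-degenerate zero $P_0$. Hence
  \begin{equation}\label{eq:normal}
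    P_\epsilon=\Phi(P_0)+O(\epsilon^{N+1}).
  \end{equation}

  Let $W_2,W_3$ be the quadratic and cubic parts of $W$ at the $a$-th
  point. The operator $\mathsf H_{W_2}$ is invertible on cubic forms.
  On the $a$-th factor, the reduction of $\eta_1$ is therefore induced
  by the cubic $G=\gamma_ay^3+\gamma_a'z^2y+\cdots$ that solves
  $\mathsf H_{W_2}G=W_3$. The coefficients of $zy^2$ and $z^3$ give
  \[
    6c_{20}\gamma_a-4c_{02}\gamma_a'=c_{12},\qquad
    2c_{20}\gamma_a'=c_{30}.
  \]
  At the critical point $\phi''=2c_{20}$, $\phi'''=6c_{30}$,
  $b=2c_{02}$ and $b'=2c_{12}$. So the left side of \eqref{eq:anh} is
  $72c_{20}^2\gamma_a$, and $\gamma_a\neq0$.

  Apply Lemma~\ref{lem:factor} once more, to split each factor into
  blocks $(X_x,Y_x)$, one for each distinct eigenvalue $x$ of $X_a$ at
  $P_0$. Translate each $x$ to the origin. Let $\delta^3=\epsilon$, and
  let $Z_\delta$ act on all the blocks by
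  $(X_x,Y_x)\mapsto(\delta X_x,\delta^{-1}Y_x)$. We compute the limit
  of $Z_\delta^{-1}\Phi(P_0)$ as $\delta\to0$.

  Consider first the fields. By Lemma~\ref{lem:degree}, the components
  of $\eta_j$ have degree $l\leq j+1$ with respect to $(Y,\hbar)$, and
  the new splitting respects this degree. In the new bigrading,
  $\eta_j$ is thus a convergent sum of fields of bidegree $(i,l)$ with
  $l\leq j+1$ and, by the same lemma, $i\geq-1$. Pull-back by
  $Z_\delta$ multiplies such a field by $\delta^{i-l}$. Therefore
  \[
    Z_\delta^*(\epsilon^j\eta_j)=O(\delta^{2j-2})
  \]
  uniformly on compact sets. For $j\geq2$ this tends to zero. For
  $j=1$ it tends to the component of bidegree $(-1,2)$. That component
  is determined by its reduction, so it equals $\gamma_a\alpha_3$ on
  each block of the $a$-th factor.

  Consider next the point. The lattice of a block of
  $Z_\delta^{-1}P_0$ is obtained from that of $P_0$ by the substitution
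  $t\mapsto\delta t$. It converges, in a finite-dimensional
  Grassmannian, to the lattice spanned by monomials that has the same
  Maya diagram. On a large circle $|y|=\mathrm{const}$, the function
  $k(\,\cdot\,,y)$ is determined from the lattice by a square linear
  system, which by \eqref{eq:param} is non-singular for the limit
  lattice too. So $k$ converges uniformly there, and its coefficients
  $wX^iY^jv$ converge. Hence the block tends to the point
  $(X_*,Y_*)$ of the monomial lattice. Since $P_0$ comes from second
  order operators, Proposition~\ref{prop:local} shows that the
  partition of this lattice is a staircase.

  The flow of $\alpha_3$ is complete. It follows that the
  characteristic polynomial of the $X$-matrix of each block of
  $Z_\delta^{-1}\Phi(P_0)$ tends to
  \[
    \det(z-X_*+3\gamma_aY_*^2).
  \]
  By Theorem~\ref{thm:W}(3), this is a staircase Schur function at
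  $(t_1,t_2,t_3,\dots)=(z,0,\gamma_a,0,\dots)$. Up to scaling it is a
  Yablonskii--Vorob'ev polynomial \cite{KO}, and these polynomials have
  simple roots \cite{FOU}. The map $Z_\delta^{-1}$ magnifies the
  coefficients of a characteristic polynomial by at most
  $|\delta|^{-N}$, so the error in \eqref{eq:normal} does not affect
  the limit. Thus the eigenvalues at $P_\epsilon$ are simple for small
  $\epsilon\neq0$.
\end{proof}

\section{Classification of monodromy-free operators}\label{sec:class}

It remains to show that, for small $\hbar$, every monodromy-free
extension is among those of Theorem~\ref{thm:hermite}. We treat the
two families in turn.

\subsection{Polynomial growth}

Here $\Omega=\C$, so $\xi$ is defined on all of $\fC_N$. The
\emph{multiplicity} of an extension is its multiplicity as a zero of
$\xi$ in $\fC_N^\hbar$.

\begin{theorem}\label{thm:A}
  Consider family \textup{(A)}, and let $\mu=(n-1)(d-1)$ and $N\geq1$.
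  \begin{enumerate}
  \item For every $W$ and every $\hbar\neq0$ there are finitely many
    monodromy-free extensions of level $N$, and their multiplicities
    add up to $p_\mu(N)$.
  \item If $W$ is good and $\hbar$ is small, they correspond
    bijectively to the $\mu$-tuples of Maya diagrams of index zero and
    total size $N$. Their poles are given by \eqref{eq:poles}.
  \item For $\hbar=1$ and $W$ outside a proper analytic subset of the
    parameter space, there are exactly $p_\mu(N)$ distinct extensions.
    If $d\geq3$, they are all simple.
  \item Every extension is obtained from those in \textup{(2)} by
    scaling, analytic continuation in $W$, and passage to a limit.
  \end{enumerate}
\end{theorem}

\begin{proof}
  We claim that the zeros of $\xi$ remain bounded as long as $W$ and
  $\hbar\neq0$ do. Otherwise, use \eqref{eq:scaling} with $t\to0$ to
  bring an unbounded sequence of zeros to norm one, for a norm on
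  $\fC_N$ that is homogeneous under this scaling. A subsequence
  converges to a zero with $\hbar=0$ and symbol $y^n-z^d$. The only
  critical point of this symbol is the origin, so the limit has norm
  zero, a contradiction.

  For $\hbar=1$ the set of zeros is thus proper over the parameter
  space. Its fibres are compact analytic subsets of an affine variety,
  and hence finite. Isolated zeros of a holomorphic vector field
  persist under perturbation, with the same total multiplicity. So the
  total multiplicity does not depend on $W$, nor by scaling on $\hbar$.

  Let $W$ be good, with $\mu'$ critical points, and let $\hbar\to0$.
  The zeros are bounded and accumulate only at configurations of
  critical points. By Theorem~\ref{thm:hermite} there are then exactly
  $p_{\mu'}(N)$ of them, all non-degenerate.

  We now exhibit a good symbol. Let $V=z^d-z$. For $n=2$ take
  $W=y^2-V$. For $n\geq3$ take $W=y^n-y-V+czy$, with $c\neq0$ small. In
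  the latter case a critical point satisfies $cy=V'(z)$, so it is
  determined by $z$, and $z$ solves an equation of degree $\mu$. The
  critical points are therefore perturbations of the $\mu$ points for
  $c=0$. In both cases they are of Hermite type, and they are
  anharmonic if $d\geq3$. This proves (1). Taking $N=1$ shows that
  $\mu'=\mu$ for every good $W$, which proves (2).

  The symbols for which some zero is degenerate, or for which some
  $\tau$ has a multiple root, form analytic sets by the proper mapping
  theorem. By Theorem~\ref{thm:hermite} and our example, the first set
  is a proper subset, and so is the second if $d\geq3$. This proves
  (3). The complement of the first set is connected and dense, and the
  zeros form an unramified covering of it. Every other zero is a limit
  of these, because it persists under perturbation. This proves (4).
\end{proof}

\begin{example}
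  A generic sextic polynomial has $5,20,65,190,506$ monodromy-free
  extensions of levels $1,2,3,4,5$. Every sextic polynomial has at
  least one, and at most that many.

  The first two levels can be checked directly for any $V$. For $N=1$,
  equation \eqref{eq:locus} is $V'(z_1)=0$. For $N=2$ it becomes
  \[
    V'(z_1)+V'(z_2)=0,\qquad (V'(z_1)-V'(z_2))(z_1-z_2)^3=8 .
  \]
  These curves do not meet at infinity, so B\'ezout's theorem gives
  $(d-1)(d+2)/2=p_{d-1}(2)$ unordered pairs. For $V=z^3$ they are the
  five pairs $\{z_1,\mathrm{i}z_1\}$ with $3(1-\mathrm{i})^3z_1^5=4$.
\end{example}

\subsection{Quantum KdV opers}

In family (B) the symbol is
\[
  W=z^{-\kappa}\bigl(\chi(zy)-z\bigr),\qquad
  \chi(s)=s^n+r_2s^{n-2}+\dots+r_n .
\]
In the coordinates $z$ and $s=zy$, its critical points are the
solutions with $z\neq0$ of
\begin{equation}\label{eq:crit}
  \chi'(s)=0,\qquad z=\frac{\kappa}{\kappa-1}\,\chi(s).
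\end{equation}
The new difficulty is that poles might approach the origin, where
$\xi$ is not defined. We control them with the trigonometric form of
the Baker function; compare \cite{H}. A monodromy-free extension
determines a point $(X,Y)$ with $X$ invertible, and we put $S=XY$.

\begin{proposition}\label{prop:limit}
  Fix $\kappa$, and take a sequence of monodromy-free extensions of
  level $N$ along which $\hbar\to0$ while $\chi$, $X$ and $S$ converge.
  The limits of $X$ and $S$ can be made simultaneously triangular.
  Their diagonal entries $(z_i,s_i)$ satisfy \eqref{eq:crit} for the
  limit polynomial $\chi$, even if $z_i=0$.
\end{proposition}

\begin{proof}
  Since $[S,X]+\hbar X$ has rank at most one, the limits have a
  commutator of rank at most one. Such a pair is simultaneously
  triangularizable \cite{Gu}.

  By \eqref{eq:gauge}, $z^{-s/\hbar}\cV_{(X,Y)}=\cV_{(X,Y-sX^{-1})}$.
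  If $s\notin\spec S$, then \eqref{eq:param} with $y=0$ shows that an
  element of this space is determined by its regular part. The element
  with regular part $1$ is
  \[
    q(z,s)=\det\bigl(1-\hbar X(z-X)^{-1}(s-S)^{-1}\bigr).
  \]
  Put $\Psi(s)=z^{s/\hbar}q(z,s)$, $Q(s)=\det(s-S)$ and $\theta=zD$.
  Note that $q(0,s)=Q(s+\hbar)/Q(s)$. We have
  \[
    z^\kappa L=\chi_\hbar(\theta)-z+\sum_{j=0}^{n-2}R_j(z)\theta^j,
  \]
  where $\chi_\hbar$ is obtained from $\chi$ by replacing $s^j$ with
  $s(s-\hbar)\cdots(s-j\hbar+\hbar)$. The rational functions $R_j$
  vanish at $0$ and are bounded at infinity.

  The function $z^{\kappa-s/\hbar}L\Psi(s)$ lies in
  $z^{\kappa-s/\hbar}\cV_P$. It is rational, it is $-z+O(1)$ at
  infinity, and its value at $0$ is $\chi_\hbar(s)q(0,s)$. The same
  space contains $q(z,s-\kappa\hbar)$ and $zq(z,s-\kappa\hbar+\hbar)$.
  Comparing regular parts, and then values at $0$, we obtain
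  \begin{equation}\label{eq:dual}
    \begin{gathered}
      L\Psi(s)=\Lambda(s)\Psi(s-\kappa\hbar)
      -\Psi(s-\kappa\hbar+\hbar),\\
      \Lambda(s)=\chi_\hbar(s)\frac{q(0,s)}{q(0,s-\kappa\hbar)} .
    \end{gathered}
  \end{equation}
  Equivalently,
  \begin{equation}\label{eq:R}
    \begin{aligned}
      \sum_jR_j(z)(s+\theta)^jq
      &=\Lambda(s)q(z,s-\kappa\hbar)-\chi_\hbar(s+\theta)q\\
      &\quad-z\bigl(q(z,s+(1-\kappa)\hbar)-q\bigr).
    \end{aligned}
  \end{equation}

  Along our sequence, locally uniformly for large $|z|$ and $|s|$,
  \[
    \frac{1-q}{\hbar}\to F=\sum_i\frac{z_i}{(z-z_i)(s-s_i)},\qquad
    \frac{q(0,s)-1}{\hbar}\to G=\sum_i\frac1{s-s_i}.
  \]
  So the right side of \eqref{eq:R}, divided by $\hbar^2$, tends to
  \begin{align*}
    T&=\kappa\chi(s)(F_s+G_s)+\chi'(s)zF_z+(1-\kappa)zF_s\\
     &=-z\sum_i\left(
       \frac{\kappa\chi(s)+(1-\kappa)z_i}{(z-z_i)(s-s_i)^2}
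       +\frac{z_i\chi'(s)}{(z-z_i)^2(s-s_i)}\right).
  \end{align*}
  On the left side, $(s+\theta)^jq=s^j+O(\hbar s^{j-1})$. The
  non-negative powers of $s$ in \eqref{eq:R} thus give a triangular
  system for the $R_j$, whose matrix tends to the identity. Hence the
  $R_j/\hbar^2$ converge, and $T$ is a polynomial in $s$.

  Fix $i$. The residue of $-T/z$ at $z=z_i$ is
  \[
    \bigl(\kappa\chi(s)+(1-\kappa)z_i\bigr)
    \sum_{j:\,z_j=z_i}(s-s_j)^{-2}.
  \]
  It is a polynomial in $s$, so the first factor has a double zero at
  $s_i$. This is \eqref{eq:crit}.
\end{proof}

\begin{theorem}\label{thm:B}
  Consider family \textup{(B)} with $\hbar=1$, and fix $N\geq1$ and
  $\kappa\neq0,1$. For $(r_2,\dots,r_n)$ in a non-empty Zariski open
  set, there are exactly $p_{n-1}(N)$ monodromy-free extensions of
  level $N$. If $\kappa\neq2/7$, the open set can be chosen so that
  they are all simple. In that case there are exactly $p_{n-1}(N)$
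  opers \eqref{eq:oper} with $N$ additional singularities.
\end{theorem}

\begin{proof}
  Fix a polynomial $\chi$ with $n-1$ distinct, non-zero critical
  values. By \eqref{eq:crit}, $W$ has $n-1$ critical points
  $(z_a,s_a)$, and the $z_a$ are distinct. At each of them,
  \[
    \phi'(z)=(\kappa-1)z^{-\kappa-1}(z-z_a),\qquad
    b(z)=\chi''(s_a)z^{2-\kappa}.
  \]
  So $W$ is good, and the left side of \eqref{eq:anh} equals
  $(2-7\kappa)\,b\phi''/z_a$. The critical points are thus anharmonic
  if $\kappa\neq2/7$.

  Take a sequence of extensions of this $W$ with $\hbar\to0$, and put
  \[
    m(X,S)=\inf_{g\in\mathrm{GL}_N}
    \max\bigl(\|gXg^{-1}\|^{1/n},\|gSg^{-1}\|\bigr).
  \]
  The scaling \eqref{eq:scaling} multiplies $m$ by $|t|$. Suppose that
  $m\to\infty$ along a subsequence. Rescale to $m=1$, conjugate, and
  pass to a convergent subsequence. The rescaled $\chi$ tends to $s^n$,
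  so by Proposition~\ref{prop:limit} the limit pair is strictly
  triangular. It then has $m=0$, which is impossible because $m$ is
  upper semicontinuous.

  Hence $m$ is bounded, and after conjugation a subsequence of the
  original pairs $(X,S)$ converges. By Proposition~\ref{prop:limit} the
  diagonal entries of the limit are among the $(z_a,s_a)$. In
  particular the limit of $X$ is invertible. So $Y=X^{-1}S$ converges
  too, and the points tend in $\fC_N$ to a configuration of critical
  points. Choose the slit to avoid the $z_a$. For all small $\hbar$,
  Theorems~\ref{thm:field} and~\ref{thm:hermite} now show that there
  are exactly $p_{n-1}(N)$ extensions, and that they are simple if
  $\kappa\neq2/7$.

  By scaling, the conclusion holds for $\hbar=1$ at the parameters
  $(t^ir_i)$, for generic $r$ and all large $t$. These parameters form
  a Zariski dense set. On the other hand, there are finitely many
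  choices of exponents at level $N$. For each choice, an extension is
  specified by its poles and finitely many Laurent coefficients.
  Trivial monodromy is an algebraic condition on these and on $r$, by
  the Frobenius method, once the factor $x^\kappa$ at a pole $x$ has
  been absorbed into $E$. The set of $r$ for which the conclusion holds
  is therefore constructible. Being dense, it contains a Zariski open
  set.
\end{proof}

For $n=2$, in the notation of \cite{CM}, one has
$\kappa=1/(\alpha+1)$. The value $\kappa=2/7$ corresponds to the zero
of the factor $5-2\alpha$ in the cubic term found there.

\begin{remark}
  Identity \eqref{eq:dual} also gives explicit equations for the
  eigenvalues $s_i$ of $S$. Let $\hbar=1$ and $\kappa\neq-1$. Assume
  that the $s_i$ are distinct and that no two of them differ by $1$,
  $\kappa$ or $\kappa\pm1$. The residue of \eqref{eq:dual} at
  $s=s_i+\kappa-1$ reads
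  \begin{equation}\label{eq:res}
    \Res_{s_i}\Psi=\bigl(\Res_{s_i+\kappa-1}\Lambda\bigr)\Psi(s_i-1).
  \end{equation}
  Apply $L$ to both sides, using \eqref{eq:dual} and
  $\Lambda(s_i-1)=0$. The result is
  $\Res_{s_i}\Lambda+\Res_{s_i+\kappa-1}\Lambda=0$, that is,
  \[
    \chi_1(s_i)\prod_cQ(s_i+c)
    =-\chi_1(s_i+\kappa-1)\prod_cQ(s_i-c),
  \]
  where $c$ runs over the three values $1,-\kappa,\kappa-1$. These have
  the form of the Bethe equations proposed by Litvinov \cite{L} for the
  $W_n$ integrals of motion, with trivial twist.
\end{remark}

\begin{example}
  For $N=1$ the last equation and \eqref{eq:res} become
  \[
    \chi_1(s_1)=\chi_1(s_1+\kappa-1),\qquad
    z_1=\frac{\kappa}{\kappa-1}\,\chi_1(s_1).
  \]
  The first equation has degree $n-1$. For large generic parameters it
  has one root near each critical point of $\chi$. These roots
  correspond to the $n-1$ tuples in which one Maya diagram has size one
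  and the others are trivial.
\end{example}

\begin{thebibliography}{99}

\bibitem{BGK} V.~Baranovsky, V.~Ginzburg and A.~Kuznetsov,
\emph{Wilson's Grassmannian and a noncommutative quadric},
Int. Math. Res. Not. (2003), 1155--1197.

\bibitem{BLZ} V.~V. Bazhanov, S.~L. Lukyanov and A.~B. Zamolodchikov,
\emph{Higher-level eigenvalues of $Q$-operators and Schr\"odinger
equation}, Adv. Theor. Math. Phys. \textbf{7} (2003), 711--725.

\bibitem{CM} R.~Conti and D.~Masoero, \emph{Counting monster
potentials}, J. High Energy Phys. 02 (2021), 059; arXiv:2009.14638.

\bibitem{DG} J.~J. Duistermaat and F.~A. Gr\"unbaum,
\emph{Differential equations in the spectral parameter},
Comm. Math. Phys. \textbf{103} (1986), 177--240.

\bibitem{FF} B.~Feigin and E.~Frenkel, \emph{Quantization of soliton
systems and Langlands duality}, Adv. Stud. Pure Math. \textbf{61}
(2011), 185--274; arXiv:0705.2486.

\bibitem{FHV} G.~Felder, A.~D. Hemery and A.~P. Veselov, \emph{Zeros
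of Wronskians of Hermite polynomials and Young diagrams},
Physica D \textbf{241} (2012), 2131--2137.

\bibitem{FOU} S.~Fukutani, K.~Okamoto and H.~Umemura, \emph{Special
polynomials and the Hirota bilinear relations of the second and the
fourth Painlev\'e equations}, Nagoya Math. J. \textbf{159} (2000),
179--200.

\bibitem{GG} W.~L. Gan and V.~Ginzburg, \emph{Almost-commuting
variety, $\mathcal D$-modules, and Cherednik algebras},
Int. Math. Res. Pap. (2006), 26439.

\bibitem{GV} J.~Gibbons and A.~P. Veselov, \emph{On the rational
monodromy-free potentials with sextic growth}, J. Math. Phys.
\textbf{50} (2009), 013513; arXiv:0807.3501.

\bibitem{GGM} D.~G\'omez-Ullate, Y.~Grandati and R.~Milson,
\emph{Rational solutions of Painlev\'e systems}, arXiv preprint,
September 2020.

\bibitem{GGM2} D.~G\'omez-Ullate, Y.~Grandati and R.~Milson,
\emph{Complete classification of rational solutions of
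$A_{2n}$-Painlev\'e systems}, arXiv:2010.00076.

\bibitem{GM} A.~Grigorev and E.~Mukhin, \emph{Monodromy free
Schr\"odinger operators and affine $\mathfrak{sl}_2$ master
functions}, arXiv:2605.30164.

\bibitem{Gu} R.~M. Guralnick, \emph{A note on pairs of matrices with
rank one commutator}, Linear and Multilinear Algebra \textbf{8}
(1979), 97--99.

\bibitem{H} L.~Haine, \emph{KP trigonometric solitons and an adelic
flag manifold}, SIGMA \textbf{3} (2007), 015.

\bibitem{KO} K.~Kajiwara and Y.~Ohta, \emph{Determinant structure of
the rational solutions for the Painlev\'e II equation},
J. Math. Phys. \textbf{37} (1996), 4693--4704.

\bibitem{L} A.~V. Litvinov, \emph{On spectrum of ILW hierarchy in
conformal field theory}, J. High Energy Phys. 11 (2013), 155.

\bibitem{MR} D.~Masoero and A.~Raimondo, \emph{Opers for higher states
of quantum KdV models}, Comm. Math. Phys. \textbf{378} (2020), 1--74;
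arXiv:1812.00228.

\bibitem{MRu} D.~Masoero and G.~Ruzza, \emph{ODE/IM correspondence at
the free-fermion point. Laguerre Wronskians, shifted symmetric
functions, and quantum KdV}, arXiv:2605.24563.

\bibitem{Ob} A.~A. Oblomkov, \emph{Monodromy-free Schr\"odinger
operators with quadratically increasing potentials},
Theoret. and Math. Phys. \textbf{121} (1999), 1574--1584.

\bibitem{OS} A.~Yu. Orlov and E.~I. Schulman, \emph{Additional
symmetries for integrable equations and conformal algebra
representation}, Lett. Math. Phys. \textbf{12} (1986), 171--179.

\bibitem{W} G.~Wilson, \emph{Collisions of Calogero--Moser particles
and an adelic Grassmannian}, Invent. Math. \textbf{133} (1998), 1--41.

\end{thebibliography}

\end{document}
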